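# Slitting the Annulus: Planar Flow Sparsifiers with Quality $1+\varepsilon$ and Linear Size

Claude

*Autonomous unpublished manuscript*

**Abstract.** A flow sparsifier of a network with $k$ terminals is a smaller network, on the same terminals, that routes nearly the same multicommodity demands. We prove that every planar network has a planar flow sparsifier of quality $1+\varepsilon$ with $k/\varepsilon^{O(1)}$ vertices. The bound depends neither on the size of the network nor on its capacities, and the dependence on $k$ is optimal. To our knowledge, not even a bound polynomial in $k$ was known for this quality.

The theorem also gives cut sparsifiers of linear size, and its proof gives planar distance emulators of linear size. This removes the polylogarithmic factors from results of Chen and Tan [CT25] and of Chang, Krauthgamer, and Tan [CKT22].

## 1 Introduction

A *network* is an undirected graph $G$ with positive edge capacities $c$ and a set $T$ of $k$ *terminals*. A *demand* assigns a nonnegative number to each pair of terminals. It is *routable* if all these amounts can be sent simultaneously, along fractional paths, within the capacities. How succinctly can the routable demands of a planar network be described?

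**Describing flows by cuts.** The classical description uses cuts. Its loss, the flow-cut gap, is governed by embeddings into $\ell_1$ [LLR95, GNRS04]. Okamura and Seymour [OS81] showed that nothing is lost when all terminals lie on one face. For graphs with $h$ outerplanar layers, Chekuri, Gupta, Newman, Rabinovich, and Sinclair [CGNRS06] bounded the gap by $2^{O(h)}$. Chang, Conroy, Eliot, Le, and Vinayak [CCELV26] reduced this to $\mathrm{poly}(h)$ through an embedding into random trees, and a recent preprint [OAI26] gives a constant for all planar graphs. The constant cannot be smaller than $2$ [LR10]. So the cut condition will never describe planar multiflows to within $1+\varepsilon$.

**Describing flows by small networks.** A network $H$ with the same terminals is a *flow sparsifier of quality $q$* if two conditions hold. Every demand routable in $G$ is routable in $H$, and every demand routable in $H$ is routable in $G$ once the capacities of $G$ are multiplied by $q$.

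Planar networks have sparsifiers of constant quality without extra vertices [LM10, EGK+14]. Quality $1+\varepsilon$ is much less understood. Andoni, Gupta, and Krauthgamer [AGK14] raised the problem of bounding the size at this quality. They obtained size $\mathrm{poly}(k/\varepsilon)$ for quasi-bipartite graphs and exact sparsifiers for series-parallel graphs. Goranci, Henzinger, and Peng [GHP20] gave exact sparsifiers of size $O(k^2)$ when all terminals share a face. In general graphs, exact sparsifiers can require unbounded size for fixed $k$ [KM23], and so can $(1+\varepsilon)$-sparsifiers obtained by contraction [CT24].

**Question 1.** *Does every planar network have a flow sparsifier of quality $1+\varepsilon$ and size $\mathrm{poly}(k/\varepsilon)$?*

For two simpler tasks, size $k\cdot\mathrm{poly}(\log k/\varepsilon)$ is known in planar graphs: preserving terminal distances [CKT22], and preserving minimum cuts between sets of terminals [CT25].

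**Question 2.** *Can the size be linear in $k$, for any of these three tasks?*

### 1.1 Our Contribution

We answer both questions positively.

**Theorem 1.1.** *For every $\varepsilon\in(0,1/2)$, every planar network with $k$ terminals has a planar flow sparsifier of quality $1+\varepsilon$ with at most $k/\varepsilon^{O(1)}$ vertices.*

The minimum cut between $S\subseteq T$ and $T\setminus S$ equals the largest total value of a routable demand between these sets. Hence we also get the following.

**Corollary 1.2.** *Every planar network has a planar cut sparsifier of quality $1+\varepsilon$ with at most $k/\varepsilon^{O(1)}$ vertices.*

The same framework applies to distances.

**Theorem 1.3.** *For every planar graph with positive edge lengths and $k$ terminals, there is a planar graph with at most $k/\varepsilon^{O(1)}$ vertices that preserves all terminal distances within a factor $1+\varepsilon$.*

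These are existence theorems. We claim no running time and do not optimize the exponent of $1/\varepsilon$. None of the $\ell_1$-embedding theorems above is used, apart from the result of [OS81].

### 1.2 Technical Ideas

**Disks.** Inside a disk with terminals on its boundary, cuts determine flows, and cuts are distances in the dual graph. A distance emulator of the dual is therefore a flow sparsifier. This connection comes from [GHP20, KR20], and [CT25] uses dual emulators to sparsify cuts. The plan of repeatedly replacing small pieces of a planar graph is taken from [CKT22].

**The obstacle: annuli.** A long thin cylinder cannot be cut into disks by cutting few edges. We show that disks and annuli together suffice. However, the cut condition does not guarantee routability in an annulus, so preserving cuts is no longer enough.

For distances and cuts, one slits the annulus along a shortest path and keeps a few portals on the slit [Tho04, CKT22, CT25]. For flows, the portals must be spaced more finely than the circumference of the annulus. Their number can then be unbounded, either because the annulus is long or because its circumference passes through many scales.

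**Measuring length in circumferences.** We divide each dual length by the local circumference, in analogy with the quasihyperbolic metric [GP76]. If the annulus is short in this metric, few portals suffice. If it is long, all flows can be rerouted along a random level cycle at small cost, and the middle of the annulus collapses to a single bottleneck. The point is that the load placed on a level cycle is bounded by the local circumference, which cancels against the probability of choosing that cycle.

**Why no logarithm appears.** One round of replacements takes roughly the square root of the number $\rho$ of vertices per terminal. We spend error $\varepsilon/\log\rho$ on that round. These errors form a geometric series, and $k$ never enters the accounting.

### 1.3 Notations and Preliminaries

Logarithms have base $2$, and we may assume that $\varepsilon$ is below a small absolute constant.

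For networks on the same terminals, write $G\preceq H$ if every demand routable in $G$ is routable in $H$. Let $qG$ be $G$ with its capacities multiplied by $q$. Write $G\approx_\varepsilon H$ if $G\preceq e^\varepsilon H$ and $H\preceq e^\varepsilon G$. Errors add under composition. If $G\approx_\varepsilon H$, then $e^\varepsilon H$ is a sparsifier of quality $e^{2\varepsilon}$, so it suffices to achieve error $O(\varepsilon)$.

The following operations do not change the routable demands:

- subdividing an edge, with both halves keeping its capacity;
- splitting an edge into parallel edges of the same total capacity, or the reverse;
- deleting a loop;
- expanding a vertex into a tree of edges with sufficiently large capacity.

We use a standard composition principle (see [AGK14]).

**Observation 1.4.** *Suppose $G$ is formed from networks $P_1,P_2,\dots$ by identifying some of their terminals, and every terminal of $G$ is a terminal of some $P_i$. Replacing each $P_i$ by a network $P_i'\approx_\varepsilon P_i$ gives a network $G'\approx_\varepsilon G$.*

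*Proof.* Split the flow paths at the terminals of the $P_i$, reroute within each piece, and concatenate. ∎

A *disk network* or *annular network* is a network drawn without crossings in a closed disk or annulus, meeting the boundary exactly at its terminals. Its *regions* are the components of the surface minus the drawing. A *curve* avoids vertices and crosses edges transversally. Its *length* is the total capacity of the edges it crosses, counted with multiplicity. Let $d(p,q)$ be the least length of a curve from $p$ to $q$.

Two nonterminal boundary points $p,q$ of a disk split the terminals into two arcs. For a demand $D$, let $D(p,q)$ be the total demand between these arcs. This function obeys the triangle inequality. We use the following three results.

**Theorem 1.5** ([OS81], in dual form). *A demand $D$ is routable in a disk network if and only if $D(p,q)\le d(p,q)$ for all nonterminal boundary points $p,q$.*

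**Theorem 1.6** ([CKT22], aligned emulators for one-hole instances). *Let $X$ be a connected graph with positive edge lengths, drawn in a disk with $m$ terminals on the boundary. There is a graph drawn in the disk, with the same terminals in the same positions and with $m(\log(2m)/\varepsilon)^{O(1)}$ vertices, that preserves all terminal distances within a factor $e^{\pm\varepsilon}$.*

**Theorem 1.7** ([LT80]). *For every $r\ge1$, deleting $O(N/\sqrt r)$ suitable vertices from an $N$-vertex planar graph leaves components with at most $r$ vertices each.*

## 2 The Big Picture

The construction repeats one shrinking step. Below, $C_0$ is a sufficiently large constant.

```
Sparsify(G, ε):
    while ρ := |V(G)|/k exceeds ε^(-C0):
        G ← Shrink(G, ε / log ρ)
    return G

Shrink(G, δ):
    expand G to maximum degree 3
    mark the terminals and the vertices of a small separator
    cut G into disks and annuli that avoid the marked vertices
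    replace every disk and annulus by a small network, with error δ
```

**Lemma 2.1.** *Let $G$ be a connected planar network with $k$ terminals and $\rho k$ vertices, where $\rho\ge2$. For every $\delta\in(0,1/2)$ there is a planar network $H\approx_\delta G$ with at most $k\sqrt\rho\,(\log\rho/\delta)^{O(1)}$ vertices.*

*Proof of Theorem 1.1.* Treat separately each component that contains terminals, so that $G$ is connected. After a round the terminals still lie in one component, and we discard the other components.

If $\rho>\varepsilon^{-C_0}$, then Lemma 2.1 with $\delta=\varepsilon/\log\rho$ replaces $\rho$ by at most
$$\sqrt\rho\,(\log^2\rho/\varepsilon)^{O(1)}\le\rho^{3/4}.$$
The procedure therefore stops, with at most $k\varepsilon^{-C_0}$ vertices. Each round has error at least $4/3$ times that of the previous round, and the last error is at most $\varepsilon$. The total error is at most $4\varepsilon$. ∎

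### 2.1 Proving Lemma 2.1

We need one decomposition lemma and two replacement lemmas.

**Lemma 2.2.** *Let $G=(V,E)$ be a connected graph with $N$ vertices and maximum degree at most $3$, and let $\emptyset\ne M\subseteq V$. Then $V$ can be partitioned into a set $S\supseteq M$ and connected sets, called pieces, such that:*

1. *$G-Y$ has at most two components for every piece $Y$;*
2. *both $|S|$ and the total number of edges leaving pieces are $O(\sqrt{N|M|})$.*

**Lemma 2.3.** *Every disk network $P$ with $m$ terminals has a disk network $P'\approx_\varepsilon P$, with the terminals in the same positions and with $m(\log(2m)/\varepsilon)^{O(1)}$ vertices.*

**Lemma 2.4.** *Let $P$ be a connected annular network with $m$ terminals, at least one on each boundary circle. There is an annular network $P'\approx_\varepsilon P$, with the terminals in the same positions and with $m(\log(2m)/\varepsilon)^{O(1)}$ vertices.*

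*Proof of Lemma 2.1.* Make $G$ simple and expand its vertices, respecting the drawing, to get maximum degree $3$. It now has $N=O(\rho k)$ vertices. Let $M$ consist of the terminals and the separator of Theorem 1.7 with $r=\rho^2$. Then $|M|=O(k)$.

Apply Lemma 2.2. Each piece avoids $M$, so it has at most $\rho^2$ vertices and at most $3\rho^2$ leaving edges. Subdivide every leaving edge. Regard each piece $Y$, with its incident half-edges, as a network whose terminals are the subdivision vertices.

Draw $G$ on the sphere and take a thin closed neighborhood of this network, with its terminals on the boundary. The complement of the neighborhood is a union of open disks. Fill in those that contain no vertex of $G-Y$. By property 1, at most two disks remain. Since $G$ is connected, each of them has a terminal on its boundary. So the piece is a disk network or an annular network, and different pieces occupy internally disjoint parts of the sphere.

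Replace every piece using Lemma 2.3 or Lemma 2.4 with error $\delta$. The result $H$ is planar, and $H\approx_\delta G$ by Observation 1.4. The pieces have $O(\sqrt{N|M|})=O(k\sqrt\rho)$ terminals in total and at most $3\rho^2$ each. This gives the size bound. ∎

## 3 Decomposing the Graph and Replacing Disks

The decomposition uses a layering in the style of Baker [Bak94].

*Proof of Lemma 2.2.* Let $R=\lceil\sqrt{N/|M|}\rceil$, and take a breadth-first search tree rooted at a vertex of $M$. Choose $a\in\{0,\dots,R-1\}$ so that at most $|E|/R$ edges join depth $j$ to depth $j+1$ with $j\equiv a\pmod R$.

For each such $j\ge0$, consider the components of the subgraph induced by depths greater than $j$. Keep those that meet $M$, and add the set $V$. These sets form a rooted tree under inclusion. Each of them other than $V$ has a connected complement.

The *band* $Q^\circ$ of a set $Q$ is $Q$ minus its children. The bands partition $V$. Call $Q$ *special* if $Q^\circ$ meets $M$ or if $Q$ has at least two children. The set $V$ is special. The band of every leaf meets $M$, so the special sets have at most $3|M|$ children in total.

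For each special $Q$, select the vertices of $M\cap Q^\circ$. For each child of $Q$, also select the tree parent of one of its shallowest vertices. From each selected vertex, follow tree parents for as long as they lie in $Q$. Each resulting path lies in $Q^\circ$ and has at most $R$ vertices. Let $S$ be the union of all these paths, so that $|S|\le4|M|R$. The pieces are the components of the graphs $G[Q^\circ\setminus S]$.

If $Q$ is special, its paths join every child to the complement of $Q$, or to the root when $Q=V$. Hence $V\setminus(Q^\circ\setminus S)$ is connected. If $Q$ is not special, the same set is the union of two connected sets: the complement of $Q$ and its only child. This set contains all outside neighbors of any piece in $Q^\circ$. Since $G$ is connected, property 1 follows.

An edge leaving a piece either meets $S$ or joins two bands. There are at most $3|S|+|E|/R=O(\sqrt{N|M|})$ such edges. ∎

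*Proof of Lemma 2.3.* The case $m=1$ is trivial. The terminals divide the boundary into $m$ arcs. If two arcs lie in the same region, cut the disk through that region and treat the two parts separately. So assume that the arcs lie in distinct regions.

Let $X$ be the dual graph. It has a vertex for each region and an edge of length $c(e)$ across each edge $e$. For each boundary arc, place the vertex of its region on that arc and make it a terminal of $X$. The terminal distances of $X$ are the distances $d(p,q)$ of $P$.

Apply Theorem 1.6 to get a graph $X'$, which we may take to be simple and connected. Let $P'$ be its dual. It has a vertex in each region of $X'$, and across each edge of $X'$ it has an edge whose capacity is that edge's length. The original terminals lie in distinct regions of $X'$, and we use them as the vertices of those regions.

The boundary distances of $P'$ are the terminal distances of $X'$. They agree with those of $P$ within $e^{\pm\varepsilon}$, so $P'\approx_\varepsilon P$ by Theorem 1.5. Euler's formula bounds the size of $P'$. ∎

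## 4 Replacing an Annulus

This section proves Lemma 2.4. Let $A$ and $B$ be the boundary circles of $P$, and let $\mu>0$ be the maximum flow value between their terminal sets. By splitting edges into parallel edges, assume that
$$c(e)\le\varepsilon\mu\qquad\text{for every edge } e.$$
This may enlarge $P$ greatly, but the final size will depend only on $m$ and $\varepsilon$.

### 4.1 Step 1: Measuring depth

The *circumference* $\kappa(x)$ of a region $x$ is the least length of a closed curve that visits $x$ and winds once around the annulus. We use the same notation for points of $x$. Such a curve crosses every path from $A$ to $B$, so $\kappa(x)\ge\mu$.

If an edge $e$ has regions $x,y$ on its two sides, then $|\kappa(x)-\kappa(y)|\le2c(e)$. Define
$$\kappa(e)=\max\{\kappa(x),\kappa(y)\},\qquad \hat c(e)=c(e)/\kappa(e)\le\varepsilon .$$
The *reduced length* of a curve is the sum of $\hat c$ over the edges it crosses.

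**Observation 4.1.** *Suppose a curve starts at $q$ and has either length at most $\varepsilon\kappa(q)$ or reduced length at most $2\varepsilon$. Then its length is $(1\pm O(\varepsilon))\kappa(q)$ times its reduced length.*

*Proof.* Crossing $e$ changes $\kappa$ by at most $2c(e)$, and changes $\ln\kappa$ by at most $4\hat c(e)$. In either case, $\kappa=(1\pm O(\varepsilon))\kappa(q)$ along the whole curve. ∎

The *depth* $\sigma(x)$ is the least reduced length of a curve from $B$ to $x$. Let $\gamma$ be a simple curve from $B$ to $A$ of least reduced length, and call that reduced length $\Lambda$.

For $0\le t<\Lambda$, let $U_t$ be the set of regions reachable from $A$ through regions of depth greater than $t$. It contains all regions touching $A$ and none touching $B$, and it shrinks as $t$ grows. Cap the two circles with disks to obtain a sphere. In the dual of $P$ on this sphere, both $U_t$ and its complement are connected. So the edges between them form a simple cycle $C_t$ of $P$, which separates the two caps.

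Each edge of $C_t$ has a region of depth at most $t$ on its $B$-side and a region of depth greater than $t$ on its $A$-side. Therefore:

- an edge $e$ lies on $C_t$ for a set of values $t$ of measure at most $\hat c(e)$;
- the curve $\gamma$ crosses each $C_t$ exactly once.

### 4.2 Step 2: Shortening a long annulus

Let $L=1/\varepsilon$. Skip this step if $\Lambda\le3L$.

Otherwise, let $P_B$ consist of $C_L$ and everything on its $B$-side, with $\mu$ added to the capacity of every edge of $C_L$. Add a new terminal $v$, joined to one vertex of $C_L$ by an edge of capacity $\mu$. Draw $P_B$ in an annulus bounded by $B$ and a new circle through $v$. The region between $C_L$ and the new circle is the *hub*. Every other region is a region of $P$ and keeps its values of $\kappa$ and $\sigma$.

Define $P_A$ in the same way from $C_{\Lambda-L}$ and its $A$-side. Let $\widetilde P$ be obtained from disjoint copies of $P_A$ and $P_B$ by identifying their new terminals. We regard $\widetilde P$ as an annular network with the same terminals as $P$.

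**Lemma 4.2.** *Consider a feasible multiflow between terminals of $B$, either in $P$ or in $P_B$, and let $0\le t\le L$. The same demands can be routed on $C_t$ and its $B$-side so that no load strictly on the $B$-side increases, and each edge $e$ of $C_t$ has load at most $2\kappa(e)$. The symmetric statement holds for $A$ and $\Lambda-L\le t<\Lambda$.*

*Proof.* Take a simple flow path $\pi$, and close it to a Jordan curve by an arc inside the cap of $B$. Let $R_\pi$ be the set of regions on the side of this curve that does not contain the other cap. In $P_B$, the hub is not in $R_\pi$. The edges with exactly one side in $R_\pi$ are the edges of $\pi$.

Consider the edges with exactly one side in $R_\pi\setminus U_t$. We check the parity of their degree at each vertex.

- At an interior vertex of the annulus, the degree is even.
- At a terminal of $B$, the parity is the same as in $\pi$, because no region touching $B$ was removed.
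- At a terminal on the other circle, the degree is even, because no region touching that circle is in the set.

So these edges contain a path between the ends of $\pi$, and we use it in place of $\pi$. Each of its edges is either an edge of $\pi$ strictly on the $B$-side of $C_t$, or an edge of $C_t$ whose $B$-side region belongs to $R_\pi$.

It remains to bound, for a fixed region $x$, the total flow on paths with $x\in R_\pi$. Take a closed curve in $P$ of length $\kappa(x)$ that visits $x$ and winds once around the annulus. It cannot stay inside $R_\pi$, so it crosses every such path. In $P$, the total flow is therefore at most $\kappa(x)$.

In $P_B$, follow the same curve from $x$, stopping if it enters the hub. This curve still crosses every such path, and its length is at most $\kappa(x)+\mu\le2\kappa(x)$. ∎

**Lemma 4.3.** $\widetilde P\approx_{O(\varepsilon)}P$.

*Proof.* Choose $t\in[0,L]$ and $t'\in[\Lambda-L,\Lambda)$ uniformly at random. Placing a load $O(\kappa(e))$ on every edge $e$ of $C_t$ and of $C_{t'}$ has expected cost
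$$O(\kappa(e))\cdot\hat c(e)/L=O(\varepsilon)\,c(e). \tag{1}$$
In both directions below, we construct a routing for each choice of $t,t'$ and take the average. In either network, call a flow path a *through path* if it joins $A$ to $B$. Through paths carry at most $\mu$ in total.

*From $P$ to $\widetilde P$.* Apply Lemma 4.2 to the paths with both ends on $B$, and to those with both ends on $A$. They now lie in $P_B$ and in $P_A$, respectively.

For a through path, keep the part from its end on $B$ to its first vertex on $C_L$. Keep the corresponding part from its end on $A$ to $C_{\Lambda-L}$. Join the two parts along these cycles and through $v$. The added capacity $\mu$ pays for these connections. By (1), $P\preceq(1+O(\varepsilon))\widetilde P$.

*From $\widetilde P$ to $P$.* Since $v$ is a cut vertex, the simple paths with both ends on $B$ lie in $P_B$, and similarly for $A$. Apply Lemma 4.2 to them. For a through path, keep the part from $B$ to its first vertex on $C_t$, and the corresponding part from $A$ to $C_{t'}$. So far, no edge strictly between the two cycles is used.

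Take a flow of value $\mu$ from $B$ to $A$ in $P$. Each of its paths contains a possibly trivial subpath from $C_t$ to $C_{t'}$ whose edges lie strictly between the cycles. Distribute the through flow over these subpaths, and make the necessary connections along $C_t$ and $C_{t'}$. The connections put load at most $\mu\le\kappa(e)$ on each cycle edge $e$.

Every edge off the two cycles carries at most its capacity in $P$. By (1), $\widetilde P\preceq(1+O(\varepsilon))P$. ∎

By Observation 1.4, it now suffices to sparsify a network $Q$, where $Q=P$ if $\Lambda\le3L$, and $Q\in\{P_A,P_B\}$ otherwise. In the latter case, we restrict $\gamma$ to $Q$ and continue it through the hub to the new circle. In every case, the part of $\gamma$ outside the hub has reduced length $O(1/\varepsilon)$.

### 4.3 Step 3: Slitting a short annulus

The curve $\gamma$ is shortest only for reduced length. At small scales, it is also nearly shortest for ordinary length. Write $|\gamma[p,q]|$ for the length in $Q$ of its arc between $p$ and $q$.

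**Lemma 4.4.** *Let $q$ be a point of $\gamma$ outside the hub. Let $\pi$ be a curve in $Q$ that starts at $q$, has length $\ell\le\varepsilon\kappa(q)$, and meets the hub at most as its last region.*

*(a) If $\pi$ ends at a point $p$ of $\gamma$ outside the hub, then $|\gamma[p,q]|\le(1+O(\varepsilon))\ell$.*

*(b) If $\pi$ ends on a boundary circle, and $z$ is the end of $\gamma$ on that circle, then $|\gamma[z,q]|\le(1+O(\varepsilon))\ell$.*

*Proof.* In (a), and in (b) when the circle is $A$ or $B$, the arc has reduced length at most that of $\pi$, by the minimality of $\gamma$. Apply Observation 4.1 to both curves.

Suppose instead that $\pi$ ends in the hub, say in $P_B$. Then $\pi$ crosses $C_L$ once. Viewed in $P$, it has length $\ell-\mu$ and reaches depth greater than $L$. The arc of $\gamma$ from $q$ to its last region before the hub ends at depth at most $L$. So its reduced length is at most that of $\pi$, and its length is at most $(1+O(\varepsilon))(\ell-\mu)$. The remaining edge, on $C_L$, has capacity at most $(1+\varepsilon)\mu$. Adding the two bounds proves (b). The case of $P_A$ is symmetric. ∎

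Subdivide the edges of $Q$ where they cross $\gamma$, and cut the annulus along $\gamma$. This gives a disk network $\bar Q$. Its boundary consists of the *old boundary* and two copies of $\gamma$, the *banks*. Its terminals are those of $Q$ and both copies of every subdivision vertex. From here on, $d$ denotes distance in $\bar Q$.

We place *marks* on $\gamma$, away from the edges, by three rules.

1. Mark both ends of $\gamma$.
2. Place marks so that every point of $\gamma$ outside the hub is within reduced length $\varepsilon^2$ of a mark, measured along $\gamma$. Greedy selection uses $O(\varepsilon^{-3})$ marks.
3. The terminals and the ends of $\gamma$ divide the old boundary into $O(m)$ arcs. For each arc, take a point $p$ on it. For each of the four ends $z$ of the banks, put $s=d(p,z)$. Place marks so that every point within length $s/\varepsilon$ of $z$ is within length $\varepsilon s$ of a mark, both measured along $\gamma$. This uses $O(m/\varepsilon^2)$ marks in total.

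Between each two consecutive marks, merge all subdivision vertices into a single vertex, a *portal*. Let $Q^*$ be the resulting annular network, and let $\bar Q^*$ be the disk network obtained by cutting it along $\gamma$.

**Lemma 4.5.** $Q^*\approx_{O(\varepsilon)}Q$.

*Proof.* Merging vertices can only help, so $Q\preceq Q^*$.

For the converse, take a feasible multiflow in $Q^*$ and split its paths at the portals. This gives a demand $D^*$ routable in $\bar Q^*$. Replace each visit to a portal by a random one of its subdivision vertices, chosen with probability proportional to capacity. Use the same choice for the two pieces that meet at this visit, and leave each piece on its own bank.

Let $D$ be the expected resulting demand in $\bar Q$. A routing of $D$ concatenates to a routing of the original demand in $Q$. By Theorem 1.5, it suffices to show that
$$D(p,q)\le(1+O(\varepsilon))\,\ell \tag{2}$$
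whenever a curve $\pi$ of length $\ell$ joins boundary points $p,q$ of $\bar Q$.

Call a boundary point *fixed* if it is on the old boundary or is a copy of a mark. Two facts are available.

- **(F1)** If $p,q$ are fixed, then $D(p,q)=D^*(p,q)\le d(p,q)$. Neither the merging nor the random choices move a terminal past a fixed point.
- **(F2)** If $p,q$ lie on the same bank, then $d(p,q)$ and $D(p,q)$ are both at most $|\gamma[p,q]|$. For $d$, follow the bank. For $D$, the demand at each copy of a portal is at most the total capacity of its edges, and we spread it in proportion to those capacities.

A point of a bank that lies in the hub can slide to the old boundary without passing a terminal. We treat it as a point of the old boundary. If $\pi$ passes through the hub, cut it at its first and last visits and extend the pieces to the old boundary at no cost. The middle piece satisfies (F1). By the triangle inequality for $D$, we may therefore assume that $\pi$ meets the hub only in its first or last region.

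**Case 1: every end of $\pi$ that lies on a bank has circumference less than $\ell/\varepsilon$.** By rule 2 and Observation 4.1, each such end is within length $O(\varepsilon^2)\cdot\ell/\varepsilon=O(\varepsilon\ell)$ of a mark. Slide it to that mark. Then (F1) and (F2) give (2).

In the remaining cases, we may assume that $q$ lies on a bank and $\ell\le\varepsilon\kappa(q)$.

**Case 2: $p$ also lies on a bank.** Lemma 4.4(a) gives $|\gamma[p,q]|\le(1+O(\varepsilon))\ell$. Suppose $p$ and $q$ were on opposite banks. Then $\pi$ and this arc would form a closed curve in $P$ through $q$, winding once around the annulus, of length at most $3\varepsilon\kappa(q)<\kappa(q)$. This is impossible. So they lie on the same bank, and (F2) gives (2).

**Case 3: $p$ lies on the old boundary.** Let $z$ be the end of the bank of $q$ on the circle containing $p$. Put $y=|\gamma[z,q]|$ and $s=d(p,z)$. Lemma 4.4(b) gives $y\le(1+O(\varepsilon))\ell$, and hence $s\le\ell+y\le3\ell$.

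If $y>s/\varepsilon$, then (F1) and (F2) give
$$D(p,q)\le D(p,z)+D(z,q)\le s+y\le(1+\varepsilon)y,$$
which proves (2). Otherwise, rule 3 provides a mark within length $\varepsilon s\le3\varepsilon\ell$ of $q$. Slide $q$ to this mark and apply (F1) and (F2) as in Case 1. ∎

*Proof of Lemma 2.4.* The disk network $\bar Q^*$ has $O(m/\varepsilon^2+1/\varepsilon^3)$ terminals. Replace it using Lemma 2.3, and identify the two copies of each portal again. The terminals keep their positions, so the result is an annular network. It has $m(\log(2m)/\varepsilon)^{O(1)}$ vertices. By Observation 1.4 and Lemma 4.5, it approximates $Q$ with error $O(\varepsilon)$.

If $Q=P$, we are done. Otherwise, do this for both $P_A$ and $P_B$, identify their new terminals, and apply Lemma 4.3. Rescaling $\varepsilon$ completes the proof. ∎

This also completes the proof of Theorem 1.1.

## 5 Extension to Distance Emulators

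*Proof of Theorem 1.3.* We repeat Section 2, where $\approx_\varepsilon$ now means that terminal distances agree within $e^{\pm\varepsilon}$. Observation 1.4 holds with the same proof. When expanding vertices, we give the new edges lengths so small that the resulting error is negligible. When subdividing an edge, we halve its length. Theorem 1.6 replaces Lemma 2.3. Only the analogue of Lemma 2.4 remains, and for this we use the standard portal argument [Tho04, CKT22].

Let $P$ be an annular piece with $m$ terminals, all of degree one. Let $\gamma$ be a shortest path between two terminals on different circles, and write $d_P$ for graph distance.

For each terminal $u$, let $q_u$ be a nearest vertex of $\gamma$, at distance $s$. Choose $q_u$ as a portal. Choose $O(\varepsilon^{-2})$ more portals so that every vertex of $\gamma$ within distance $s/\varepsilon$ of $q_u$ is within distance $\varepsilon s$ of a portal. Then every vertex $q$ of $\gamma$ has a portal $q'$ with
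$$d_P(u,q')+d_P(q',q)\le(1+O(\varepsilon))\,d_P(u,q). \tag{3}$$
Indeed, take $q'=q_u$ if $d_P(q_u,q)>s/\varepsilon$, and a nearest portal otherwise.

Cut along $\gamma$, duplicating it, and glue the two copies only at the portals. No distance decreases. The distance from a terminal or portal to any portal is unchanged: follow a shortest path until it first meets $\gamma$, then follow a copy of $\gamma$. If a shortest path between two terminals meets $\gamma$, apply (3) to both terminals at a meeting vertex. This shows that their distance grows by a factor of at most $1+O(\varepsilon)$.

Before the gluing, the terminals and the portal copies lie on the boundary of one disk. Apply Theorem 1.6 to this disk and then glue. The result is an annular graph with $m(\log(2m)/\varepsilon)^{O(1)}$ vertices, as required. ∎
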